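# The dimension of almost isometric embeddings of subspaces of $L_p$ into $\ell_p^N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_p(d,\varepsilon)$ be the least $N$ such that every $d$-dimensional subspace of $L_p$ embeds into $\ell_p^N$ with distortion $1+\varepsilon$. For every $p\ge1$ that is not an even integer, and for all $d$ and $\varepsilon$, we show that $N_p(d,\varepsilon)$ equals
$$d^{\max\{1,p/2\}}\,\varepsilon^{-2(d-1)/(d+2p)}$$
up to logarithmic factors. For $p>2$ this gives the lower bound $\widetilde\Omega(d^{p/2}/\varepsilon^2)$, which was open. We also prove, with no logarithmic loss, that $\ell_2^d$ requires $N\ge cd/\varepsilon^2$ whenever $1/\varepsilon$ is at most polynomial in $d$. In that range, Gordon's bound for Euclidean subspaces of $\ell_1^N$ and the Reis–Rothvoss theorem are therefore optimal up to constants.

## 1. Introduction

Throughout, scalars are real, $1\le p<\infty$, $d\ge2$ and $0<\varepsilon\le1/2$. For a normed space $X$, let $N_p(X,\varepsilon)$ be the least $N$ for which some linear map $T:X\to\ell_p^N$ satisfies $\|x\|\le\|Tx\|_p\le(1+\varepsilon)\|x\|$. Let $N_p(d,\varepsilon)$ be the supremum of $N_p(X,\varepsilon)$ over all $d$-dimensional $X\subset L_p[0,1]$. Put
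$$\alpha=\max\{1,p/2\},\qquad \theta(d)=\frac{2(d-1)}{d+2p}=2-\frac{4p+2}{d+2p}.$$
Note that
$$\varepsilon^{-\theta(d)}\le\varepsilon^{-2}\le e^{4p+2}\varepsilon^{-\theta(d)}\qquad\text{if }d\ge\log(1/\varepsilon).\tag{1}$$
For even $p$, isometric embeddings exist, so $N_p(d,\varepsilon)$ stays bounded as $\varepsilon\to0$.

### Previous results

**Upper bounds.** Work of Schechtman, Bourgain–Lindenstrauss–Milman [BLM] and Talagrand gives
$$N_p(d,\varepsilon)\le C_p\,d^\alpha\varepsilon^{-2}\log^C(d/\varepsilon);\tag{2}$$
see [LT, §15.5]. Reis and Rothvoss [RR] proved $N_1(d,\varepsilon)\le Cd/\varepsilon^2$. For $1<p<2$, Dai and Kosov proved the bounds $Cd\varepsilon^{-2}\log d$ [DK1] and $O_{p,\varepsilon}(d)$ [DK2]. For $p>2$, the bound $O_{p,\varepsilon}(d^{p/2})$ is due to Pellegrino–Teixeira [PT] and Dai–Kosov [DK3].

**Fixed dimension.** For $p\notin2\mathbb Z$ one has $N_p(d,\varepsilon)\asymp_{d,p}\varepsilon^{-\theta(d)}$. The lower bound is from [BLM, LLW]. The upper bound is due to Li [Li1], following Matoušek [Ma] and Siegel for $p=1$. The dependence of the constants on $d$ was not determined.

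**Joint lower bounds.** For fixed $\varepsilon$, the order $d^\alpha$ is necessary [FLM]. Let $p\notin2\mathbb Z$ and $d\gtrsim\log(1/\varepsilon)$. Li, Wang and Woodruff [LWW] proved the lower bound $\widetilde\Omega(\varepsilon^{-2})$, and Li [Li2] improved it to $d/(\varepsilon^2\operatorname{polylog}(d/\varepsilon))$. The bound $\widetilde\Omega(d^{p/2}/\varepsilon^2)$ for $p>2$ is stated as open in [Li2]. Even for coresets, which may only select and reweight coordinates, the lower bound recorded in [LMW, §1.4] is $\widetilde\Omega(d^{p/2}/\varepsilon+d/\varepsilon^2)$.

**Euclidean space.** Sharpening [FLM], Gordon [Go] proved $N_p(\ell_2^d,\varepsilon)\le Cd/\varepsilon^2$ for $1\le p<2$; see also [Sc]. For $p>2$, Paouris, Valettas and Zinn [PVZ] obtained $C_p(d/\varepsilon^2+d^{p/2}/\varepsilon)$. These results use random subspaces. I know of no earlier lower bound for arbitrary embeddings of $\ell_2^d$ in which $d$ and $\varepsilon^{-2}$ multiply.

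### New results

**Theorem 1.** *Let $p\notin2\mathbb Z$ and $k=\min\{d,\,1+\lceil\log(1/\varepsilon)\rceil\}$. Then*
$$N_p(d,\varepsilon)\ge c_p\,k^{-\alpha-p-1/2}\,d^\alpha\varepsilon^{-\theta(d)}.$$
*In particular, if also $p>2$ and $d\ge\log(1/\varepsilon)$, then*
$$N_p(d,\varepsilon)\ge \frac{c_p\,d^{p/2}}{\varepsilon^2\log^{(3p+1)/2}(1/\varepsilon)}.$$

This also answers the coreset question of [LMW, §1.4] for non-even $p$. Indeed, a strong coreset for rank-$(d-1)$ approximation in $\mathbb R^d$ preserves the $\ell_p$ cost of every hyperplane through the origin, so it is a subspace embedding.

**Theorem 2.** *Let $p\notin2\mathbb Z$, $A\ge1$ and $\varepsilon\ge d^{-A}$. Then*
$$N_p(\ell_2^d,\varepsilon)\ge c_{p,A}\,d/\varepsilon^2 .$$
*If $p>2$, then also $N_p(\ell_2^d,\varepsilon)\ge c_{p,A,\delta}\,d^{p/2}\varepsilon^{-1+\delta}$ for every $\delta>0$.*

Together with [RR] and [Go], this gives, for $\varepsilon\ge d^{-A}$,
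$$N_1(d,\varepsilon)\asymp_A d/\varepsilon^2,\qquad N_p(\ell_2^d,\varepsilon)\asymp_{p,A}d/\varepsilon^2\quad(1\le p<2).$$
So in this range the least number of segments in a zonotope that $(1+\varepsilon)$-approximates the Euclidean ball has order exactly $d/\varepsilon^2$.

The next theorem makes the constant in [Li1] polynomial in $d$. It also shows that Theorem 2 needs some lower bound on $\varepsilon$.

**Theorem 3.** *For every $p\ge1$, $\;N_p(d,\varepsilon)\le C_p\,d^{2p+1}\varepsilon^{-\theta(d)}$.*

**Corollary 4.** *For $p\notin2\mathbb Z$, all $d\ge2$ and all $0<\varepsilon\le1/2$,*
$$c_p\log^{-C_p}(2/\varepsilon)\le\frac{N_p(d,\varepsilon)}{d^{\alpha}\,\varepsilon^{-\theta(d)}}\le C_p\log^{C_p}(d/\varepsilon).$$

*Proof.* The lower bound is Theorem 1. For the upper bound, use Theorem 3 when $d<\log(1/\varepsilon)$, and use (1) and (2) otherwise. ∎

The proof of Theorem 2 also determines the spherical cap discrepancy in high dimension. Let $\sigma$ be the uniform probability measure on the unit sphere, and put
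$$\operatorname{disc}(\mu)=\sup_{x,t}\big|(\mu-\sigma)\{u:\langle u,x\rangle\ge t\}\big|.$$

**Theorem 5.** *If $d\le N\le d^A$, every probability measure $\mu$ on $S^{d-1}$ supported on at most $N$ points has $\operatorname{disc}(\mu)\ge c_A\sqrt{d/N}$.*

Random points achieve $C\sqrt{d/N}$ by the standard Vapnik–Chervonenkis bound, so this is sharp.

I do not determine the exact logarithmic factors in Corollary 4, nor the joint behaviour for even $p\ge4$.

### Methods

The second-moment method of [BLM] shows that an embedding of $\ell_2^k$ must spread its mass over about $\varepsilon^{-\theta(k)}$ coordinates. For Theorem 1 we build a space containing about $(d/k)^\alpha$ exact copies of $\ell_2^k$. We then show that, on average, a coordinate can serve only boundedly many of them. Nearly orthogonal vectors also produce a factor $d^{p/2}$ in [LWW]. The arguments of [LWW, Li2] count bits, which costs a factor $d$ when bits are converted to coordinates. We count coordinates directly.

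For Theorem 2 we apply the second-moment method to a matrix-valued function, obtained by differentiating with respect to a Gaussian covariance. Derivatives are also extracted from norm values in [Li2], at a logarithmic cost. We avoid that cost by using a difference formula whose remainder has a fixed sign.

Theorem 3 follows the scheme of [Ma, Li1], but needs no low-crossing matching.

## 2. Gaussian preliminaries

We write $|\cdot|$ for the Euclidean norm. Matrices and tensors carry the Hilbert–Schmidt norm $\|\cdot\|$ unless stated otherwise. The letter $\xi$ denotes a standard Gaussian variable and $g$ a standard Gaussian vector. In §§2–3, constants depend only on $p$.

Let $h_n$ be the orthonormal Hermite polynomials and $\hat\phi(n)=\mathbb E\phi(\xi)h_n(\xi)$. For unit vectors $u,v$,
$$\mathbb E\,h_n(\langle u,g\rangle)h_m(\langle v,g\rangle)=\delta_{nm}\langle u,v\rangle^n.$$
Hence, if $\lambda$ is a finite signed measure on the sphere, $V$ is a bounded scalar or matrix function, and $\mathbb E\phi(\xi)^2<\infty$, then
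$$\mathbb E\Big\|\int\phi(\langle u,g\rangle)V(u)\,d\lambda\Big\|^2=\sum_n\hat\phi(n)^2\Big\|\int u^{\otimes n}\otimes V(u)\,d\lambda\Big\|^2.\tag{3}$$

The heat equation for the Gaussian density gives
$$\hat\phi(2j)=\frac{2^j}{\sqrt{(2j)!}}\,\frac{d^j}{dv^j}\mathbb E\phi(\sqrt v\,\xi)\Big|_{v=1}.$$
Take $\phi(s)=(a+s^2)^\gamma$, where $a>0$, or $a=0$ and $\gamma>0$. Then
$$\hat\phi(2j)=\frac{2^jj!}{\sqrt{(2j)!}}\binom\gamma j\,\mathbb E\big[\xi^{2j}(a+\xi^2)^{\gamma-j}\big].\tag{4}$$
This is nonzero for every $j$ if $\gamma\notin\{0,1,2,\dots\}$. For $\phi(s)=|s|^p$ with $p\notin2\mathbb Z$, we have $|\binom{p/2}{j}|\asymp j^{-1-p/2}$, and so
$$\hat\phi(2j)^2\asymp j^{-p-3/2}\qquad(j\ge1).\tag{5}$$

On $S^{k-1}$,
$$\Big\|\int u^{\otimes2j}d\sigma\Big\|^2=\int u_1^{2j}d\sigma=\prod_{i=0}^{j-1}\frac{2i+1}{2i+k}\le\min\Big\{\Big(\frac{2j}k\Big)^j,\ \Big(1+\frac{2j}k\Big)^{-(k-1)/2}\Big\}.\tag{6}$$
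For the last bound, estimate each factor by $\exp(-\frac{k-1}{2i+k})$ and compare the sum with an integral.

Now suppose that $b_1,\dots,b_N\in\mathbb R^k$ and $\rho>0$ satisfy
$$\rho|x|^p\le\sum_i|\langle b_i,x\rangle|^p\le(1+\varepsilon)^p\rho|x|^p\qquad(x\in\mathbb R^k).\tag{7}$$
Discard zero vectors and put
$$u_i=b_i/|b_i|,\qquad w_i=|b_i|^p\Big/\sum_l|b_l|^p,\qquad \mu=\sum_i w_i\delta_{u_i}.$$
On the unit sphere, the function $x\mapsto\int|\langle u,x\rangle|^pd\mu$ has mean $\int|u_1|^pd\sigma$. Its maximum is at most $(1+\varepsilon)^p$ times its minimum. Therefore
$$\Big|\int|\langle u,x\rangle|^p\,d(\mu-\sigma)\Big|\le C\varepsilon\int|\langle u,x\rangle|^p\,d\sigma\qquad(x\in\mathbb R^k).\tag{8}$$

The next lemma is the argument of [BLM, LLW] in a form that tracks the dimension and bounds the weights.

**Lemma 6.** *If $p\notin2\mathbb Z$, $k\ge2$ and (7) holds, then*
$$\sum_i|b_i|^{2p}\le C\,k^{p+1/2}\varepsilon^{\theta(k)}\Big(\sum_i|b_i|^p\Big)^2.$$

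*Proof.* Put $x=g$ in (8), square, and take expectations. By Jensen's inequality the right side is at most $C\varepsilon^2\mathbb E|\xi|^{2p}$. So (3) and (5) give
$$\sum_{j\ge1}j^{-p-3/2}\Big\|\int u^{\otimes2j}d(\mu-\sigma)\Big\|^2\le C\varepsilon^2.$$
Let $q=\lceil k\varepsilon^{-4/(k+2p)}\rceil$. For some $j\in[q,2q]$, the squared norm in this sum is at most $C\varepsilon^2q^{p+1/2}$. For that $j$, by (6),
$$\sum_iw_i^2\le\sum_{i,l}w_iw_l\langle u_i,u_l\rangle^{2j}=\Big\|\int u^{\otimes2j}d\mu\Big\|^2\le2(q/k)^{-(k-1)/2}+C\varepsilon^2q^{p+1/2}.$$
Both terms are at most $Ck^{p+1/2}\varepsilon^{\theta(k)}$. ∎

## 3. Proof of Theorem 1

**Lemma 7.** *Let $p>2$. There are $c,S>0$ with the following property. For every $m\ge1$ there are unit vectors $v_1,\dots,v_M\in\mathbb R^m$, with $M\ge cm^{p/2}$, such that every matrix $T$ with $m$ columns satisfies*
$$\sum_j|Tv_j|^p\le2^{-p-1}\|T\|^p+S\max_j|Tv_j|^p.\tag{9}$$

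*Proof.* Choose the $v_j$ independently and uniformly on the sphere. For $J\subset[M]$ with $|J|=s$, let $V_J$ be the matrix with columns $v_j$, $j\in J$. The vectors $\sqrt m\,v_j$ are isotropic and subgaussian with an absolute constant. So [Ve, Theorem 5.39] gives
$$\mathbb P\{\sqrt m\,\|V_J\|_{\rm op}>\sqrt s+C\sqrt m+t\}\le2e^{-ct^2}.$$
There are at most $(eM/s)^s$ sets of size $s$. By a union bound, the $v_j$ can be chosen so that, for all $s\ge1$ and all $J$ of size $s$,
$$\|V_J\|_{\rm op}\le C\Big(1+\sqrt{s\log(eM/s)/m}\Big).$$

We have $\sum_{j\in J}|Tv_j|^2\le\|T\|^2\|V_J\|_{\rm op}^2$. Hence the $s$-th largest of the numbers $|Tv_j|$ is at most
$$C\|T\|\Big(s^{-1/2}+\sqrt{\log(eM/s)/m}\Big).$$
Also $\sum_{s\le M}\log^{p/2}(eM/s)\le CM$. So, for an integer $S\ge1$, the terms of $\sum_j|Tv_j|^p$ other than the $S$ largest add up to at most
$$C\big(S^{1-p/2}+Mm^{-p/2}\big)\|T\|^p.$$
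Take $S$ large and $M=\lfloor c'm^{p/2}\rfloor$ with $c'$ small. If this gives $M=0$, take $M=1$ instead, in which case (9) is trivial. ∎

**The space.** Let $k$ be as in Theorem 1 and let $m=\lfloor d/k\rfloor\ge d/(2k)$. For $p>2$, take $v_1,\dots,v_M$ from Lemma 7. For $p<2$, take $M=m$ and the standard basis of $\mathbb R^m$. In both cases $M\ge cm^\alpha$.

Give the space of $k\times m$ matrices $X$ the seminorm $(\sum_j|Xv_j|^p)^{1/p}$. The quotient by its kernel has dimension at most $d$. It is a subspace of $\ell_p^M(\ell_2^k)$, which embeds isometrically in $L_p$ by means of Gaussian variables. So, with $N=N_p(d,\varepsilon)$, there are $k\times m$ matrices $T_1,\dots,T_N$ such that for all $X$,
$$\sum_j|Xv_j|^p\le\sum_i|\langle T_i,X\rangle|^p\le(1+\varepsilon)^p\sum_j|Xv_j|^p.\tag{10}$$
With $g$ in $\mathbb R^k$, put
$$f_{ij}=|T_iv_j|^p,\qquad F_i=\max_jf_{ij},\qquad\kappa=\frac{\mathbb E|g|^p}{\mathbb E|\xi|^p}.$$
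Averaging (10) over a standard Gaussian matrix $X$ gives
$$\kappa M\le\sum_i\|T_i\|^p\le2^p\kappa M.\tag{11}$$

**Each Euclidean copy is spread out.** Fix $j$ and take $X=xv_j^{\mathsf T}$ in (10). This gives (7) with $b_i=T_iv_j$ and $\rho=\sum_l|\langle v_j,v_l\rangle|^p$. We have $1\le\rho\le C$: this is clear for $p<2$, and for $p>2$ it follows from (9) with $T=v_j^{\mathsf T}$. Averaging over $x=g$, and then applying Lemma 6, we get
$$\kappa\le\sum_if_{ij}\le C\kappa,\qquad\sum_if_{ij}^2\le C\kappa^2k^{p+1/2}\varepsilon^{\theta(k)}.\tag{12}$$

**Coordinates cannot be widely shared.** We claim that
$$\sum_iF_i\ge c\kappa M.\tag{13}$$
For $p>2$, (12), (9) and (11) give
$$\kappa M\le\sum_{i,j}f_{ij}\le\tfrac12\kappa M+S\sum_iF_i .$$
For $p<2$ we have
$$\|T_i\|^p=\Big(\sum_jf_{ij}^{2/p}\Big)^{p/2}\le F_i^{1-p/2}\Big(\sum_jf_{ij}\Big)^{p/2}.$$
Then (11), Hölder's inequality and (12) give
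$$\kappa M\le\Big(\sum_iF_i\Big)^{1-p/2}(C\kappa M)^{p/2}.$$
This proves (13) in both cases.

**Conclusion.** By (13), Cauchy–Schwarz and (12),
$$c\kappa^2M^2\le N\sum_iF_i^2\le N\sum_{i,j}f_{ij}^2\le CNM\kappa^2k^{p+1/2}\varepsilon^{\theta(k)}.$$
Thus $N\ge c(d/k)^\alpha k^{-p-1/2}\varepsilon^{-\theta(k)}$. Either $k=d$, or $k\ge\log(1/\varepsilon)$ and (1) gives $\varepsilon^{-\theta(k)}\ge c\varepsilon^{-\theta(d)}$. This proves the first assertion, and the second follows from (1). ∎

## 4. Proofs of Theorems 2 and 5

For a positive semidefinite $d\times d$ matrix $B$ and $u\in S^{d-1}$, put $Q_B(u)=d\,\langle Bu,u\rangle$. Both theorems rest on the following statement.

**Proposition 8.** *Let $\beta\in\mathbb R\setminus\{0,1,2,\dots\}$ and $A\ge1$. There are $c,\eta_0>0$, depending only on $\beta$ and $A$, with the following property. Let $d^{-A}\le\eta\le\eta_0$, and let $\mu=\sum_{i=1}^Nw_i\delta_{u_i}$ be a probability measure on $S^{d-1}$ such that*
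$$\Big|\int(1+Q_B)^\beta\,d(\mu-\sigma)\Big|\le\eta\,(1+\operatorname{tr}B)^{|\beta|}\qquad\text{for all }B\succeq0.\tag{14}$$
*Then $N\ge cd/\eta^2$.*

### Two lemmas

Let $\beta'=\max\{1,\beta\}$, let $q>\beta'$ be an even integer, and put
$$\omega(z)=\min\{|z|^q,|z|^{\beta'}\}.$$

**Lemma 9.** *There is a linear combination $L$ of the functions $z\mapsto(1+lz/q)^\beta$, $0\le l\le q$, such that*
$$c\,\omega(z)\le z-L(z)\le C\,\omega(z)\qquad(z\ge-1/2).$$
*The coefficients and the positive constants $c,C$ depend only on $\beta$ and $q$.*

*Proof.* All the numbers $\binom\beta j$ are nonzero. Solving a Vandermonde system therefore gives a combination $L_0$ with $L_0(z)=z+O(|z|^q)$ near $0$. Considering also the growth at infinity, we get $|z-L_0(z)|\le C\omega(z)$ for $z\ge-1/2$.

The normalized $q$-th difference
$$D(z)=\frac{\sum_{l=0}^q(-1)^{q-l}\binom ql(1+lz/q)^\beta}{\beta(\beta-1)\cdots(\beta-q+1)}=z^q\int_{[0,1/q]^q}\big(1+z(t_1+\dots+t_q)\big)^{\beta-q}dt$$
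is another such combination. Since $q$ is even and exceeds $\beta$, the integral gives $D(z)\ge q^{-q}z^q(1+|z|)^{\beta-q}$. For an upper bound, use the integral when $|z|\le1$ and the sum when $z>1$. We obtain
$$c\min\{|z|^q,|z|^\beta\}\le D(z)\le C\omega(z).\tag{15}$$

Take $L=L_0-C'D$ with $C'$ large, so that $z-L=(z-L_0)+C'D$. The upper bound is clear. If $\beta>1$, then $D\ge c\omega$ everywhere, which gives the lower bound. If $\beta<1$, then $L_0(z)=o(z)$ at infinity, so $z-L_0(z)\ge z/2$ for all $z$ beyond some $z_0\ge1$. On $[-1/2,z_0]$ we again have $D\ge c\omega$, and the lower bound follows. ∎

**Lemma 10.** *Let $H$ be a symmetric $h\times h$ matrix and let $2r\le h$. If $|\operatorname{tr}(PH)|\le r\zeta$ for every orthogonal projection $P$ of rank $r$, then $\|H\|^2\le(18r^2+h)\zeta^2$.*

*Proof.* Let $s_1\ge\dots\ge s_h$ be the eigenvalues. The hypothesis gives $\zeta\ge s_r\ge s_{h-r+1}\ge-\zeta$. Hence
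$$\sum_{j\le r}|s_j|\le\sum_{j\le r}(s_j+2\zeta)\le3r\zeta.$$
The same bound holds for the last $r$ eigenvalues. All the others lie in $[-\zeta,\zeta]$. ∎

### Proof of Proposition 8

Fix an even $q>\max\{\beta,4A+2\}$. Constants now depend on $\beta$ and $A$. Put
$$\lambda=\mu-\sigma,\qquad r=\lceil\sqrt d\,\rceil,\qquad h=\lfloor d/2\rfloor.$$
Since $d^{-A}\le\eta_0$, taking $\eta_0$ small forces $d$ to be large. So we may assume $2r\le h$.

For an orthogonal projection $P$ of rank $r$ and $x\in\mathbb R^d$, define
$$y(u)=\frac dr|Pu|^2-1,\qquad Z(u)=2+\langle u,x\rangle^2,\qquad W(x)=\Big(2+\frac{|x|^2}d\Big)^{|\beta|}.$$
Under $\sigma$, the variable $y$ is the conditional expectation of $|Pg|^2/r-1$ given $g/|g|$. By Jensen's inequality and the moment bound for a sum of $r$ independent centred variables,
$$\int\omega(y)\,d\sigma\le\int|y|^q\,d\sigma\le Cr^{-q/2}\le C\eta.\tag{16}$$

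For $0\le t\le1$ we have $Z+ty=1+Q_B$, where
$$B=(1-t)\frac Id+t\frac Pr+\frac{xx^{\mathsf T}}d\succeq0,\qquad \operatorname{tr}B=1+\frac{|x|^2}d.$$
The function $Z^\beta L(y/Z)$ is a fixed linear combination of the functions $(Z+ly/q)^\beta$. So (14) gives
$$\Big|\int Z^\beta L(y/Z)\,d\lambda\Big|\le C\eta W(x).\tag{17}$$

Define the remainder
$$R_x=Z^{\beta-1}y-Z^\beta L(y/Z).$$
We have $y/Z\ge-1/2$. Also $Z^\beta\omega(y/Z)\le\omega(y)$, because $Z\ge1$ and $q,\beta'\ge\beta$. When $x=0$ we have $Z=2$. So Lemma 9 gives
$$0\le R_x\le C\omega(y),\qquad R_0\ge c\,\omega(y).\tag{18}$$

**Step 1: a large subspace on which the remainder is small.** Let $\Gamma=d\int uu^{\mathsf T}d\mu-I$. Then $\operatorname{tr}\Gamma=0$ and $\int y\,d\lambda=\operatorname{tr}(P\Gamma)/r$. Taking $x=0$ in (16)–(18), we obtain, for every $P$,
$$0\le c\int\omega(y)\,d\mu\le\int R_0\,d\mu\le2^{\beta-1}\frac{\operatorname{tr}(P\Gamma)}r+C\eta.\tag{19}$$

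Let $\gamma_1\le\dots\le\gamma_d$ be the eigenvalues of $\Gamma$. By (19), the mean of the first $r$ of them is at least $-C\eta$. Hence so is the mean of the first $h$. As the trace is zero,
$$(d-h)\gamma_h\le\sum_{j>h}\gamma_j=-\sum_{j\le h}\gamma_j\le C\eta h,$$
and so $\gamma_h\le C\eta$.

Let $E$ be the span of the first $h$ eigenvectors, and let $u_E$ denote the orthogonal projection of $u$ onto $E$. By (19),
$$\int\omega(y)\,d\mu\le C\eta\qquad\text{whenever }\operatorname{range}P\subset E.\tag{20}$$
Moreover, if $\eta_0$ is small,
$$d\int|u_E|^2\,d\mu=h+\sum_{j\le h}\gamma_j\ge h(1-C\eta)\ge d/4.\tag{21}$$

**Step 2: a matrix bound.** Put $\psi(s)=(2+s^2)^{\beta-1}$ and $V(u)=d\,u_Eu_E^{\mathsf T}$. Define a symmetric operator on $E$ by
$$H(x)=\int\psi(\langle u,x\rangle)\,\big(V(u)-I_E\big)\,d\lambda(u).$$
Let $P$ have rank $r$ and range in $E$. Then $\operatorname{tr}\big(P(V(u)-I_E)\big)=r\,y(u)$. By (16), (17), (18) and (20),
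$$\frac{|\operatorname{tr}(PH(x))|}r=\Big|\int Z^{\beta-1}y\,d\lambda\Big|\le C\eta W(x)+\int R_x\,d(\mu+\sigma)\le C\eta W(x).$$
Since $r^2\le4d$, Lemma 10 yields
$$\|H(x)\|\le C\eta\sqrt d\,W(x)\qquad\text{for all }x\in\mathbb R^d.\tag{22}$$

**Step 3: one Hermite component.** We have $\mathbb EW(g)^2\le C$, and $\hat\psi(q)\neq0$ by (4). So (3) and (22) give
$$\Big\|\int u^{\otimes q}\otimes\big(V(u)-I_E\big)\,d\lambda\Big\|\le C\eta\sqrt d.$$
By (14) we also have $|\int Z^\beta d\lambda|\le\eta W(x)$. Applying (3) and (4) to the function $(2+s^2)^\beta$ gives $\|\int u^{\otimes q}d\lambda\|\le C\eta$. Therefore
$$\Big\|\int u^{\otimes q}\otimes I_E\,d\lambda\Big\|\le C\eta\sqrt d.$$
Finally, $0\le\langle V(u),V(v)\rangle\le d^2$. So (6) and the choice of $q$ give
$$\Big\|\int u^{\otimes q}\otimes V(u)\,d\sigma\Big\|^2\le Cd^{2-q/2}\le C\eta^2d.$$

These three bounds and the triangle inequality give
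$$\sum_{i,l}w_iw_l\langle u_i,u_l\rangle^q\langle V(u_i),V(u_l)\rangle=\Big\|\int u^{\otimes q}\otimes V(u)\,d\mu\Big\|^2\le C\eta^2d.$$
Every term on the left is nonnegative. By Cauchy–Schwarz and (21), the diagonal terms alone contribute
$$\sum_i\big(w_i\,d\,|(u_i)_E|^2\big)^2\ge\frac{(d/4)^2}N.$$
Hence $N\ge cd/\eta^2$. ∎

### Proof of Theorem 2

An embedding of $\ell_2^d$ into $\ell_p^N$ gives a probability measure $\mu$, with at most $N$ atoms, that satisfies (8). Put $\beta=p/2$. Average (8) over a centred Gaussian vector $x$ with covariance $I+dB$. Then $\langle u,x\rangle$ has variance $1+Q_B(u)$, so
$$\Big|\int(1+Q_B)^\beta d(\mu-\sigma)\Big|\le C\varepsilon\int(1+Q_B)^\beta d\sigma\le C_p\,\varepsilon\,(1+\operatorname{tr}B)^\beta.$$
For the last step, diagonalize $B$ and use Minkowski's inequality in $L_{\lceil\beta\rceil}(\sigma)$ together with (6).

So (14) holds with $\eta=C_p\varepsilon$, and we may take $C_p\ge1$. If $\eta\le\eta_0$, Proposition 8 gives the first assertion. Otherwise $\varepsilon$ is bounded below, and the trivial bound $N\ge d$ suffices.

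Now let $p>2$. Take an even $q>\max\{\beta,A,\beta/\delta\}$, and put $\tau=\varepsilon^{1/q}\in[1/d,1]$. Fix $i$ and let $B=\tau u_iu_i^{\mathsf T}$. Let $D$ be the nonnegative function from Lemma 9. By (14), (15) and (6),
$$c\,w_i(\tau d)^{\beta}\le\int D(Q_B)\,d\mu\le C\varepsilon+C\int Q_B^q\,d\sigma\le C\varepsilon.$$
Summing over $i$ gives $N\ge c(\tau d)^\beta/\varepsilon\ge c\,d^{p/2}\varepsilon^{-1+\delta}$. ∎

### Proof of Theorem 5

The function $e^{-s^2/2}$ has total variation $2$. Hence, for every $x$,
$$\Big|\int e^{-\langle u,x\rangle^2/2}\,d(\mu-\sigma)\Big|\le2\operatorname{disc}(\mu).$$
Averaging over a centred Gaussian $x$ with covariance $dB$ turns the integrand into $(1+Q_B)^{-1/2}$. So (14) holds with $\beta=-1/2$ and any $\eta\ge2\operatorname{disc}(\mu)$.

Let $c,\eta_0$ be as in Proposition 8. Choose $0<c_1\le\eta_0$ with $c_1^2<c$, and put $\eta=c_1\sqrt{d/N}$. If $d\ge1/c_1$, then $d^{-A}\le\eta\le\eta_0$, while $N<cd/\eta^2$. Proposition 8 therefore forces $2\operatorname{disc}(\mu)>\eta$. If $d<1/c_1$, then $N$ is bounded, and a cap consisting of a single atom gives $\operatorname{disc}(\mu)\ge1/N$. ∎

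## 5. Proof of Theorem 3

We use four known results.

1. **Polynomial approximation** [Li1, Lemma 2.2]. For each integer $K\ge0$ there is a polynomial $\pi$ of degree at most $K$ such that $b(t)=|t|^p-\pi(t)$ satisfies $\int_{-1}^1|b'|\le C_p(K+1)^{-p}$. (For bounded $K$, take $\pi=0$.) Changing the constant term, we may assume $b(-1)=0$.

2. **Packing** [Ha]. In any probability space, a class of sets of VC dimension at most $n$ has a $\delta$-net of size at most $e(n+1)(2e/\delta)^n$, for $0<\delta\le1$. Distance is the measure of the symmetric difference.

3. **Šidák's lemma** [Si]. The Gaussian measure of an intersection of symmetric slabs is at least the product of their measures.

4. **Partial colouring** [Ro, Lemma 9]. There are absolute constants $c_0,c_1>0$ such that the following holds for all large $r$. Let $F\subset\mathbb R^r$ be a subspace of codimension at most $c_0r$. Let $\mathcal K\subset F$ be closed, convex and symmetric, with standard Gaussian measure in $F$ at least $e^{-c_0r}$. Then some $z\in\mathcal K\cap[-1,1]^r$ has at least $c_1r$ coordinates equal to $\pm1$.

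**Normalization.** Approximating by simple functions, at the cost of distortion $1+\varepsilon/4$, we may assume that our space lies in some $\ell_p^m$. Take an Auerbach basis $f_1,\dots,f_d$, so that $\|f_j\|_p=1$ and $\|\sum_jx_jf_j\|_p\ge\|x\|_\infty$. Normalizing in $\ell_1$ the nonzero rows of the matrix $(f_1,\dots,f_d)$, we can write
$$\Big\|\sum_jx_jf_j\Big\|_p^p=\sum_iw_i|\langle a_i,x\rangle|^p,\qquad\|a_i\|_1=1,\qquad \sum_iw_i=\Big\|\sum_j|f_j|\Big\|_p^p\le d^p.$$
Put $n=d-1$, $U_j=\{x\in[-1,1]^d:x_j=1\}$ and $U=\bigcup_jU_j$. Every vector is a multiple of a point of $U$. For $x\in U$ we have $|\langle a_i,x\rangle|\le1$ and $\sum_iw_i|\langle a_i,x\rangle|^p\ge1$. So it suffices to preserve this sum on $U$ within additive error $\varepsilon/10$.

**One reduction step.** Suppose that exactly $m\ge C'd$ weights are nonzero, with $C'$ large. We find new nonnegative weights with the same total and at most $(1-c)m$ nonzero entries, which change the sum on $U$ by at most
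$$C_p\,d^{p+1/2}\,m^{-1/\theta(d)}.\tag{23}$$

Let $I$ index the $r=\lfloor m/2\rfloor$ smallest nonzero weights. Then $w_i\le2d^p/m$ for $i\in I$. Put $\nu=c_0r/3\ge d$, and define $K$ by $K+1=\lfloor(\nu/d)^{1/n}\rfloor$. Since $d^{1/n}\le2$, we have $K+1\ge cm^{1/n}$ with $c$ absolute. Take $\pi$ and $b$ from result 1, so that
$$\tau:=\int_{-1}^1|b'|\le C_p\,m^{-p/n}.$$
Define vectors in $\mathbb R^I$ by
$$\Pi_x=\big(w_i\pi(\langle a_i,x\rangle)\big)_{i\in I},\qquad\Phi_x=\big(w_ib(\langle a_i,x\rangle)\big)_{i\in I}.$$
On each $U_j$, the vector $\Pi_x$ is a polynomial of degree at most $K$ in $n$ variables. So the vectors $\Pi_x$, $x\in U$, span a space of dimension at most $d(K+1)^n\le\nu$.

Let $\mathbb P$ be the product of the uniform measure on $I$ and the measure $|b'(t)|\,dt/\tau$ on $[-1,1]$. (If $\tau=0$, use any probability measure on $[-1,1]$.) Let
$$G_x=\{(i,t):\langle a_i,x\rangle>t\}.$$
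Since $b(s)=\int_{-1}^1\mathbf 1_{\{t<s\}}b'(t)\,dt$, Cauchy–Schwarz gives
$$|\Phi_x-\Phi_{x'}|\le\frac{2d^p}m\,\tau\sqrt{r\,\mathbb P(G_x\triangle G_{x'})}.\tag{24}$$

For $x\in U_j$, the sets $G_x$ are the positivity sets of an affine space of functions of dimension at most $n$. They therefore have VC dimension at most $n$. By result 2, $U$ has a $\delta$-net of size at most $\max\{1,(C_1/\delta)^n\}$ in the pseudometric $\mathbb P(G_x\triangle G_{x'})$, with $C_1$ absolute. So for each $l\ge0$ we can choose a $\delta_l$-net $\mathcal N_l\subset U$ with
$$\delta_l=C_14^{-l}\nu^{-1/n},\qquad|\mathcal N_l|\le\nu\,4^{nl}.$$
For $l\ge1$ and $x\in\mathcal N_l$, let $x^-$ be a nearest point of $\mathcal N_{l-1}$.

Let $F\subset\mathbb R^I$ be the orthogonal complement of $(w_i)_{i\in I}$, of all $\Pi_x$ with $x\in U$, and of all $\Phi_x$ with $x\in\mathcal N_0$. Its codimension is at most $2\nu+1\le c_0r$. Let $\mathcal K$ be the set of $z\in F$ such that
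$$|\langle z,\Phi_x-\Phi_{x^-}\rangle|\le3\sqrt{nl}\;|\Phi_x-\Phi_{x^-}|\qquad(l\ge1,\ x\in\mathcal N_l).$$
By result 3, the Gaussian measure of $\mathcal K$ in $F$ is at least
$$\exp\Big(-2\nu\sum_{l\ge1}4^{nl}e^{-9nl/2}\Big)\ge e^{-c_0r}.$$

Take $z$ from result 4. Replacing $z$ by $-z$ if necessary, at least $c_1r/2$ of its coordinates equal $-1$. Replace $w_i$ by $w_i(1+z_i)$ for $i\in I$. The weights stay nonnegative, their total is unchanged, and a fixed fraction of them vanish.

At $x\in U$, the sum changes by $\langle z,\Pi_x+\Phi_x\rangle=\langle z,\Phi_x\rangle$. By (24), $\Phi_x$ is a limit of vectors $\Phi_{x_l}$ with $x_l\in\mathcal N_l$. Following each chain $x_l,x_l^-,\dots$ down to $\mathcal N_0$ gives
$$|\langle z,\Phi_x\rangle|\le\sum_{l\ge1}3\sqrt{nl}\;\frac{2d^p}m\,\tau\sqrt{r\delta_{l-1}}\le C_p\,d^{p+1/2}\,m^{-\frac12-\frac{2p+1}{2n}}.$$
Since $\frac12+\frac{2p+1}{2n}=1/\theta(d)$, this is (23).

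**Iteration.** Repeat the step as long as
$$m>N_0:=C'd+\big(C''d^{p+1/2}/\varepsilon\big)^{\theta(d)}.$$
The values of $m$ decrease geometrically, and $1/\theta(d)\ge1/2$. So the errors (23) add up to at most $C_pd^{p+1/2}N_0^{-1/\theta(d)}$. This is at most $\varepsilon/10$ if $C''=C''(p)$ is large. Since $\theta(d)\le2$, we have $N_0\le C_pd^{2p+1}\varepsilon^{-\theta(d)}$. ∎

## References

- [BLM] J. Bourgain, J. Lindenstrauss, V. Milman, *Approximation of zonoids by zonotopes*, Acta Math. 162 (1989).
- [DK1] F. Dai, E. Kosov, *Empirical approximation of $L_p$ norms for $p\in(0,2)$*, arXiv:2611.05930.
- [DK2] F. Dai, E. Kosov, *Weighted empirical approximation of $L_p$ norms for $p\in(1,2)$*, arXiv:2612.02223.
- [DK3] F. Dai, E. Kosov, *Equal-weight sampling discretization of $L_p$ norms for $p>2$*, arXiv:2612.13782.
- [FLM] T. Figiel, J. Lindenstrauss, V. Milman, *The dimension of almost spherical sections of convex bodies*, Acta Math. 139 (1977).
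- [Go] Y. Gordon, *Some inequalities for Gaussian processes and applications*, Israel J. Math. 50 (1985).
- [Ha] D. Haussler, *Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik–Chervonenkis dimension*, J. Combin. Theory Ser. A 69 (1995).
- [Li1] Y. Li, *Optimal embeddings of constant-dimensional subspaces of $L^p$ into $\ell_p^N$*, arXiv:2607.11747.
- [Li2] Y. Li, *A near-optimal lower bound for $\ell_p$-subspace embeddings, $1\le p<2$*, arXiv:2608.14201.
- [LLW] Y. Li, H. Lin, D. Woodruff, *The $\ell_p$-subspace sketch problem in small dimensions with applications to support vector machines*, SODA 2023.
- [LMW] H. Lin, V. Mirrokni, D. Woodruff, *Nearly optimal strong coresets for $\ell_p$ subspace approximation*, arXiv:2608.26047.
- [LT] M. Ledoux, M. Talagrand, *Probability in Banach Spaces*, Springer, 1991.
- [LWW] Y. Li, R. Wang, D. Woodruff, *Tight bounds for the subspace sketch problem with applications*, SIAM J. Comput. 50 (2021).
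- [Ma] J. Matoušek, *Improved upper bounds for approximation by zonotopes*, Acta Math. 177 (1996).
- [PT] D. Pellegrino, E. Teixeira, *Sharp discretization of $L_p$ norms*, arXiv:2611.40087.
- [PVZ] G. Paouris, P. Valettas, J. Zinn, *Random version of Dvoretzky's theorem in $\ell_p^n$*, Stochastic Process. Appl. 127 (2017).
- [Ro] T. Rothvoss, *Constructive discrepancy minimization for convex sets*, SIAM J. Comput. 46 (2017).
- [RR] V. Reis, T. Rothvoss, *Linear-size $\ell_1$ sparsifiers*, arXiv:2606.28147.
- [Sc] G. Schechtman, *A remark concerning the dependence on $\varepsilon$ in Dvoretzky's theorem*, Lecture Notes in Math. 1376 (1989).
- [Si] Z. Šidák, *Rectangular confidence regions for the means of multivariate normal distributions*, J. Amer. Statist. Assoc. 62 (1967).
- [Ve] R. Vershynin, *Introduction to the non-asymptotic analysis of random matrices*, in *Compressed Sensing*, Cambridge University Press, 2012.
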